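# Almost periodic solutions of the defocusing mKdV and NLS equations with singular spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct almost periodic solutions of the defocusing mKdV and NLS equations whose Dirac operators have no absolutely continuous spectrum. For every uniformly perfect closed set with rapidly shrinking gaps, including sets of measure zero, the generalized Abel map is invertible almost everywhere and the finite-gap solutions converge. Almost every limit is a smooth solution with the prescribed spectrum, Besicovitch almost periodic in space and time. For NLS we also construct a solution that is uniformly almost periodic in spacetime and has purely singular continuous spectrum.

## 1. Introduction and Main Results

This paper concerns non-decaying solutions of the defocusing mKdV and NLS equations
$$\partial_tu=-u'''+6|u|^2u',\tag{1.1}$$
$$\partial_tu=iu''-2i|u|^2u.\tag{1.2}$$
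Both belong to the AKNS hierarchy, with Lax operator
$$\Lambda_\varphi=\begin{bmatrix}i&0\\0&-i\end{bmatrix}\frac d{dx}+\begin{bmatrix}0&\varphi\\\overline\varphi&0\end{bmatrix}.$$
We label translation, NLS and mKdV by $p=1,2,3$, and put $\Omega_p(z)=2^{p-1}z^p$.

Finite-gap solutions are quasiperiodic, because the Abel map turns these flows into linear flows on a torus [GH]. The Deift conjecture [D] asks whether almost periodic data always evolve almost periodically in time. In general they do not [CKV, Z2], although for NLS smooth bounded data give global solutions [K, KWXZ]. Positive results were proved for KdV in [BDGL, EVY], for NLS in [FLLZ, Z1], and for mKdV by Li and Lukić [LL].

These positive results build on the inverse spectral theory of Sodin and Yuditskii [SY], see also [BLY]. That theory uses Hardy spaces on Widom domains. It requires a spectrum of positive measure near each of its points, and the resulting solutions have absolutely continuous spectrum. The work closest to ours is that of Volberg and Yuditskii [VY]. For a class of Widom sets on which the Abel map is not injective, they showed that it is still injective almost everywhere. See also [DLS] for almost periodicity properties within this theory.

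Outside the Widom class, limit-periodic Jacobi matrices are known for certain Julia sets [BBM, PVY], and almost periodicity for Cantor sets has been studied numerically [M, KS]. To our knowledge, no almost periodic solution of (1.1) or (1.2) with singular spectrum was known.

We replace positive measure by positive capacity. Let $\mathsf E=\mathbb R\setminus\bigcup_{j\in J}G_j$, with bounded gaps $G_j=(a_j,b_j)$ of length $\gamma_j$. Write $\langle\lambda\rangle=(1+\lambda^2)^{1/2}$. Our assumptions are:

**(U)** $\mathsf E$ is *uniformly perfect*: for some $\delta_0>0$, the set $\{\xi:\delta_0\rho\le|\xi-\xi_0|\le\rho\}$ meets $\mathsf E$ for all $\xi_0\in\mathsf E$ and $\rho>0$.

**(D)** $\sup_j\gamma_j\langle a_j\rangle^k<\infty$ for every $k$.

Let $\mathcal D(\mathsf E)$ be the torus of divisors $D=(\mu_j,\epsilon_j)_{j\in J}$. Here $\mu_j\in[a_j,b_j]$ and $\epsilon_j=\pm1$, and the two signs are identified at the endpoints. Let $\omega_k$ be the harmonic measure of $\mathsf E\cap[b_k,\infty)$ in $\mathbb C\setminus\mathsf E$. The *generalized Abel map* is given by the formal series
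$$\mathcal A_k(D)=\pi\sum_j\epsilon_j\big(\omega_k(\mu_j)-\omega_k(a_j)\big)\in\mathbb T=\mathbb R/2\pi\mathbb Z,\qquad k\in J.\tag{1.3}$$
Following [VY], define a measure $\nu$ on $\mathcal D(\mathsf E)$ as follows. The signs are fair, mutually independent, and independent of the $\mu_j$. For finite $J_0\subset J$ and intervals $I_j\subset G_j$,
$$\nu(\mu_j\in I_j\text{ for }j\in J_0)=\det\Big[\int_{I_j}d\omega_k\Big]_{j,k\in J_0}.\tag{1.4}$$

Let $M_p$ be the continuous function on $\mathbb C$ which is symmetric about $\mathbb R$, harmonic off $\mathsf E$, zero on $\mathsf E$, and such that $M_p-\operatorname{Im}\Omega_p$ is bounded in $\mathbb C_+$. Thus $M_1$ is the Martin function. Define the Abelian integrals and frequencies by
$$\Theta_p(z)=\Omega_p(z)+\frac1\pi\int_{\mathbb R}\frac{M_p(\lambda)\,d\lambda}{\lambda-z},\qquad\eta^{(p)}_j=2\operatorname{Re}\Theta_p\big|_{G_j}.\tag{1.5}$$

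For a finite-gap set, let $\mathcal M(\alpha)$ be the value at $x=0$ of the reflectionless potential with Abel coordinates $\alpha$. If $J=\mathbb N$, let $\mathcal M_n$ be this function for $\mathsf E_n=\mathbb R\setminus\bigcup_{j\le n}G_j$. We regard it as a function on $\mathbb T^\infty$, with Haar measure.

**Theorem 1.1.** *Let $\mathsf E$ have infinitely many gaps and satisfy (U) and (D). Let $p\in\{2,3\}$.*

*(a) The series (1.3) converge $\nu$-almost everywhere, and $\mathcal A$ is an isomorphism of probability spaces from $(\mathcal D(\mathsf E),\nu)$ onto $\mathbb T^\infty$.*

*(b) The functions $\mathcal M_n$ converge in $L^2(\mathbb T^\infty)$ to a function $\mathcal M$. For a suitable representative of $\mathcal M$ and almost every $\alpha$,*
$$u(x,t)=\mathcal M(\alpha+x\eta^{(1)}+t\eta^{(p)})$$
*is a smooth global solution of NLS ($p=2$) or mKdV ($p=3$). It is almost periodic in the mean square sense of Besicovitch: jointly in $(x,t)$, in $t$ for every $x$, and in $x$ for every $t$.*

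*(c) For almost every $\alpha$, the operator $\Lambda_{u(\cdot,0)}$ has spectrum $\mathsf E$, divisor $\mathcal A^{-1}(\alpha)$, and no eigenvalues.*

**Corollary 1.2.** *If $|\mathsf E|=0$, these solutions have purely singular continuous spectrum. If $\sum_j\gamma_j<\infty$, they are bounded.*

For the first case, divide each $[m,m+1]$ into $2^{|m|}$ equal intervals and place a middle-third Cantor set in each. For the second, take the middle-third Cantor set together with $(-\infty,0]\cup[1,\infty)$.

Theorem 1.1 needs no Widom, Craig-type or arithmetic condition. On the other hand, it concerns almost every phase and almost periodicity in the mean, so it does not decide the Deift conjecture for a prescribed initial function. Our second theorem gives the original, uniform notion for a specially constructed spectrum. We prove it only for NLS.

**Theorem 1.3.** *There is a smooth solution $u$ of (1.2) with the following properties. Together with all its derivatives, it is a uniform limit on $\mathbb R^2$ of solutions periodic in both $x$ and $t$, so it is Bohr almost periodic in spacetime. For every $t$, the spectrum of $\Lambda_{u(\cdot,t)}$ has Lebesgue measure zero and is purely singular continuous.*

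In place of Hardy spaces, our proofs use a Sobolev estimate: $\sum_j\|\partial_{\alpha_j}\mathcal M_n\|_2^2$ is bounded, with uniformly small tails.

*Outline of the paper:* Section 2 expresses the derivatives of $\mathcal M$ through the resolvent function and computes the second moment of that function. Section 3 proves the Sobolev estimate. Section 4 inverts the Abel map. Section 5 constructs doubly periodic solutions with small spectrum, and Section 6 completes the proofs. Appendix A contains the smoothness estimate.

## 2. Schur Functions and Finite-Gap Solutions

For continuous $\varphi$, the operator $\Lambda_\varphi$ is in the limit point case at $\pm\infty$. Its Weyl solutions define the Schur functions $s_+=\psi_+^1(0)/\psi_+^2(0)$ and $s_-=\psi_-^2(0)/\psi_-^1(0)$. These map $\mathbb C_+$ into the unit disk and depend continuously on $\varphi$ under locally uniform convergence. Put
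$$f=\frac{1+s_+s_-}{1-s_+s_-},\quad g=\frac{2s_+}{1-s_+s_-},\quad h=\frac{2s_-}{1-s_+s_-},\quad r=f-\frac{g+h}2,\quad q=\frac{g-h}2.$$
Then $f^2-gh=1$, and $ir$ is the resolvent function of [LL]. The function $if$ is the trace of the Green matrix at the origin, so its Herglotz measure is a maximal spectral measure. As $y\to\infty$,
$$r(iy)=1-\frac{\operatorname{Re}\varphi(0)}{iy}+o(1/y).\tag{2.1}$$

Replacing $\varphi$ by $e^{i\phi}\varphi$ turns $r$ into $r_\phi=f-\frac12(e^{i\phi}g+e^{-i\phi}h)$. Each $r_\phi$ has positive real part on $\mathbb C_+$. It extends analytically across spectral gaps, with imaginary values there. The functions $f,g,h,q$ are fixed linear combinations of the $r_\phi$ with $\phi\in\frac\pi2\mathbb Z$.

If $\sigma(\Lambda_\varphi)\subset\mathsf E$, then $ir$ increases on each gap. The divisor of $\varphi$ consists of the zeros $\mu_j\in G_j$ of $r$ and the signs $\epsilon_j=q(\mu_j)$. If $ir>0$ throughout $G_j$ we put $\mu_j=a_j$, and if $ir<0$ we put $\mu_j=b_j$.

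Now let $\mathsf E$ have $n$ gaps. Put $Y=\prod_j(z-a_j)(z-b_j)$. The root $\sqrt Y\sim z^n$ is holomorphic off the closed gaps, and on gaps we take boundary values from above. We use the following classical facts about reflectionless potentials with spectrum $\mathsf E$; see [GH, Chapter 3] and [FLLZ, LL].

* The divisor parametrizes these potentials, and $\mathcal A:\mathcal D(\mathsf E)\to\mathbb T^n$ is a diffeomorphism.
* The $p$-th flow is $\alpha\mapsto\alpha+t\eta^{(p)}$. Multiplication by $e^{-i\phi}$ is $\alpha\mapsto\alpha+\phi(1,\dots,1)$.
* $f\sqrt Y$ is a real monic polynomial of degree $n$, $g\sqrt Y$ is a polynomial of degree less than $n$, and $h(z)=\overline{g(\bar z)}$. Moreover
$$r=\frac{\prod_j(z-\mu_j)}{\sqrt Y},\qquad\operatorname{Re}\mathcal M=\sum_j\Big(\mu_j-\frac{a_j+b_j}2\Big).\tag{2.2}$$
* Let $\ell_j(P)=\int_{G_j}iP/\sqrt Y\,d\lambda$. Then $\Theta_p'=P_p/\sqrt Y$, where $P_p$ is a real polynomial of degree $n+p-1$ and $\ell_j(P_p)=0$ for all $j$. On the gaps, $\omega_k'=iA_k/\sqrt Y$, where $\deg A_k<n$ and $\ell_j(A_k)=\delta_{jk}$.

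We write $\mathbb E$ and $\|\cdot\|_2$ for the mean and the $L^2$ norm with respect to Haar measure.

The determinant $\det[\omega_k'(\mu_j)]$ is a constant multiple of a Vandermonde determinant divided by $\prod_j\sqrt{Y(\mu_j)}$. It therefore has constant sign, and its integral is $\det[\delta_{jk}]=1$. So Haar measure corresponds to independent fair signs and the density $\det[\omega_k'(\mu_j)]$. Integrating out variables gives (1.4).

Invariance of Haar measure under rotation of $\varphi$ gives
$$\mathbb E|r|^2=\mathbb E\Big(|f|^2+\tfrac14|g|^2+\tfrac14|h|^2\Big)\ge\mathbb E|q|^2.\tag{2.3}$$

**Lemma 2.1.** *We have $\partial_{\alpha_k}\operatorname{Re}\mathcal M=\frac1\pi\int_{G_k}q\,d\lambda$ and $\operatorname{Im}\mathcal M(\alpha)=\operatorname{Re}\mathcal M(\alpha+\frac\pi2(1,\dots,1))$.*

*Proof.* The polynomial $S=-iq\sqrt Y$ is real and has degree less than $n$. Since $q(\mu_j)=\epsilon_j$,
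$$d\alpha_l=\pi\sum_jA_l(\mu_j)\frac{d\mu_j}{S(\mu_j)}.$$
Let $L_j$ be the Lagrange basis for the nodes $\mu_j$. The vector field $\dot\mu_j=S(\mu_j)\ell_k(L_j)/\pi$ gives $\dot\alpha_l=\ell_k(A_l)=\delta_{kl}$, so it is $\partial_{\alpha_k}$. By (2.2), $\partial_{\alpha_k}\operatorname{Re}\mathcal M=\sum_j\dot\mu_j=\ell_k(S)/\pi$. The second formula is the rotation rule. ∎

The next identity is a variant of Heine's formula for orthogonal polynomials.

**Lemma 2.2.** *We have $\mathbb Er=\Theta_1'$ and*
$$4\,\mathbb E\,r(z)r(\zeta)=\frac{\Theta_1'(z)\Theta_2'(\zeta)-\Theta_2'(z)\Theta_1'(\zeta)}{\zeta-z}.\tag{2.4}$$
*In particular, if $y=\operatorname{Im}z>0$, then $4\,\mathbb E|r(z)|^2=y^{-1}\operatorname{Im}\big(\Theta_2'(z)\overline{\Theta_1'(z)}\big)$.*

*Proof.* Evaluate the polynomials $A_1,\dots,A_n,P_1,P_2$ at the points $\mu_1,\dots,\mu_n,z,\zeta$. The leading coefficients of $P_1$ and $P_2$ are $1$ and $4$. By Vandermonde's formula, the resulting determinant equals
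$$4(\zeta-z)\det[A_k(\mu_j)]\prod_j(z-\mu_j)(\zeta-\mu_j).$$
Apply $\ell_j$ in the variable $\mu_j$, for every $j$. The first $n$ rows of the matrix become $(I,0)$, so the determinant becomes $P_1(z)P_2(\zeta)-P_2(z)P_1(\zeta)$. This proves (2.4). The other claims follow by taking $\zeta\to\infty$ and $\zeta=\bar z$. ∎

## 3. Estimates on Uniformly Perfect Sets

Let $\mathcal K$ be the class of finite-gap sets satisfying (U) and (D) with fixed constants. In this section $\mathsf E\in\mathcal K$, and **all constants depend only on $\mathcal K$**, never on the number of gaps. Filling in gaps changes $\delta_0$ by at most an absolute factor, so the sets $\mathsf E_n$ of Theorem 1.1 lie in one such class. Fix $y_*\ge1$ bounding all gap lengths.

By a theorem of Pommerenke [P], (U) implies
$$\operatorname{cap}(\mathsf E\cap[\xi-\rho,\xi+\rho])\ge c\rho\qquad(\xi\in\mathsf E,\ \rho>0).$$
A standard consequence [GM] is that every continuous subharmonic $v\ge0$ on $\overline{B(\xi,2\rho)}$ which vanishes on $\mathsf E$ satisfies
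$$\sup_{B(\xi,\rho)}v\le(1-c)\sup_{B(\xi,2\rho)}v.\tag{3.1}$$

**Lemma 3.1.** *For $p\le3$ and every $k$, $|M_p(\lambda)|\le C_k\langle\lambda\rangle^{-k}$ on $\mathbb R$.*

*Proof.* The function $v=|M_p|$ is subharmonic on $\mathbb C$. By (1.5), it is at most $|\operatorname{Im}\Omega_p|$ plus the Poisson integral of $v|_{\mathbb R}$. For $\lambda\in G_j$, apply (3.1) with $\xi=a_j$ and $\rho=\gamma_j$. On $B(a_j,2\gamma_j)$ we have $|\operatorname{Im}\Omega_p|\le C\gamma_j\langle a_j\rangle^2\le C$. Hence $\sup_{\mathbb R}v\le(1-c)\sup_{\mathbb R}v+C$, and $v\le C$ on $\mathbb R$.

At heights at most $2\gamma_j$, the Poisson kernel has mass $O(\gamma_j)$ outside a unit interval. Therefore
$$v(\lambda)\le(1-c)\sup_{|\lambda'-\lambda|\le C}v(\lambda')+C\gamma_j\langle a_j\rangle^2.$$
Multiply by $(L+|\lambda|)^k$, with $L$ so large that this weight varies by a factor less than $1+c$ over distance $C$. Take the supremum, which is finite because $v|_{\mathbb R}$ has compact support, and use (D). ∎

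In particular $|\Theta_p'-\Omega_p'|\le Cy^{-2}$ on $\mathbb C_+$.

Every product $\tilde r=\prod_j(z-\lambda_j)/\sqrt Y$ with $\lambda_j\in\overline{G_j}$ has positive real part on $\mathbb C_+$. The Schwarz–Pick lemma gives
$$|\tilde r'(z)|\le\operatorname{Re}\tilde r(z)/y.\tag{3.2}$$
This applies to $\Theta_1'$, because $P_1$ has a zero in each open gap.

The following lemma is the main estimate.

**Lemma 3.2.** *There is $\kappa\in(0,1)$ such that, for $z=\lambda+iy$ with $\operatorname{dist}(\lambda,\mathsf E)\le y\le y_*$ and $y>0$,*
$$\mathbb E|r(z)|^2\le C\langle\lambda\rangle\,y^{\kappa-1}|\Theta_1'(z)|.$$

*Proof.* Choose $\xi_0\in\mathsf E$ with $|\lambda-\xi_0|\le y$. Put $V=P_2(\xi_0)/P_1(\xi_0)$ and $F=\Theta_2-V\Theta_1$. The polynomial $P_2-VP_1$ has degree $n+1$ and vanishes at $\xi_0$. It also vanishes somewhere in each open gap, since every $\ell_j$ annihilates it. Hence
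$$F'(z)=(z-\xi_0)\tilde r(z),$$
where $\tilde r/4$ is a product as in (3.2). Since $V$ is real, Lemma 2.2 gives
$$4\,\mathbb E|r(z)|^2=y^{-1}\operatorname{Im}(F'\overline{\Theta_1'})\le\sqrt2\,|\tilde r(z)|\,|\Theta_1'(z)|.\tag{3.3}$$
It remains to bound $\tilde r$.

*Step 1: the unit scale.* At $z=\xi_0+(\pm1+i)\rho$,
$$0\le\operatorname{Re}\tilde r(z)=4\pm\frac{4\xi_0-V}{2\rho}+O\Big(\frac{1+|V|}{\rho^3}\Big).$$
Taking $\rho$ to be a large constant gives $|V|\le C\langle\xi_0\rangle$. Thus $|\tilde r(\xi_0+iy_*)|\le C\langle\xi_0\rangle$.

*Step 2: a test measure.* Use a coordinate in which $\xi_0=0$, and let $\rho>0$. By (U), there are three points of $\mathsf E\cap[-\rho/2,\rho/2]$ at mutual distances at least $c\rho$. Let $\phi_1,\phi_2,\phi_3$ be the equilibrium measures of the parts of $\mathsf E$ within $c'\rho$ of these points.

If $c'$ is small enough, the matrix of moments $\int(\xi/\rho)^l\,d\phi_i$, $l=0,1,2$, is close to a Vandermonde matrix and has a bounded inverse. So some combination $\phi$ of the $\phi_i$, with bounded coefficients, satisfies
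$$\int d\phi=0,\qquad\int\xi\,d\phi=\rho,\qquad\int\xi^2\,d\phi=0.$$
The capacity bound gives $\big|\int\log(|s-\xi|/\rho)\,d\phi(\xi)\big|\le C$ for $|s|\le2\rho$. Put
$$\psi(s)=1+\frac s\rho\int\log|s-\xi|\,d\phi(\xi),\qquad k_\rho(s)=\frac{\rho^2}{\rho^2+s^2}.$$
Then $\psi\ge\frac12$ for $|s|\le c_1\rho$, with some constant $c_1>0$. Also $|\psi|\le Ck_\rho$ on $\mathbb R$; for $|s|>2\rho$ this follows by expanding the logarithm and using the three moments.

*Step 3: hole filling.* Write
$$i\tilde r(z)=c_0+\int\Big(\frac1{s-z}-\frac s{1+s^2}\Big)d\tau(s),\qquad\tau\ge0.$$
Integrating $F'=z\tilde r$ gives, for real $\xi$,
$$\operatorname{Im}F(\xi)=-\frac{c_0\xi^2}2+\int\Big(\xi+s\log\Big|1-\frac\xi s\Big|+\frac{s\xi^2}{2(1+s^2)}\Big)d\tau(s).$$
The left side vanishes on $\mathsf E$. Integration against $\phi$ therefore yields $\int\psi\,d\tau=0$. By Step 2,
$$\tau([-c_1\rho,c_1\rho])\le C\int_{|s|>c_1\rho}k_\rho\,d\tau.$$
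Thus a fixed fraction of
$$\Pi(\rho):=\int k_\rho\,d\tau=\rho\operatorname{Re}\tilde r(i\rho)$$
comes from $|s|>c_1\rho$. On that region $k_{\delta\rho}\le\frac12k_\rho$ for a small constant $\delta$, while $k_{\delta\rho}\le k_\rho$ everywhere. So $\Pi(\delta\rho)\le(1-c)\Pi(\rho)$.

Iteration and Step 1 give $\operatorname{Re}\tilde r(\xi_0+iy)\le C\langle\xi_0\rangle y^{\kappa-1}$ for some $\kappa\in(0,1)$. Integrating (3.2) down from height $y_*$, and then horizontally, gives $|\tilde r(z)|\le C\langle\xi_0\rangle y^{\kappa-1}$. Now apply (3.3). ∎

We also need
$$\int_{\mathbb R}\frac{|\Theta_1'(\lambda+iy)|}{\langle\lambda\rangle^2}\,d\lambda\le C\log\frac{2y_*}y,\qquad0<y\le y_*.\tag{3.4}$$
Indeed, for $\rho\le y_*$, positivity gives $\int\langle\lambda\rangle^{-2}\operatorname{Re}\Theta_1'(\lambda+i\rho)\,d\lambda\le\pi\operatorname{Re}\Theta_1'(i+i\rho)\le C$. Integrating (3.2) down from height $y_*$ proves (3.4).

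**Proposition 3.3.** *There are numbers $B_j$ such that*
$$\|\partial_{\alpha_j}\mathcal M\|_2\le B_j,\qquad\max_{\overline{G_j}}M_1\le B_j,\qquad\sum_{j:\,\gamma_j\le\delta}B_j^2\le C\delta^{\kappa/4}\quad\text{for all }\delta>0.$$

*Proof.* Let $\Gamma_j\subset\mathbb C_+$ consist of the two legs of the isosceles right triangle with hypotenuse $G_j$. Put $B_j=\int_{\Gamma_j}\|r(z)\|_2\,|dz|$.

Deform the integral in Lemma 2.1 to $\Gamma_j$. Then (2.3) gives the first bound. For the second, note that $M_1$ increases with $y$ and that $|\Theta_1'|=|\mathbb Er|\le\|r\|_2$.

Lemma 3.2 applies on $\Gamma_j$. By Cauchy–Schwarz,
$$B_j^2\le C\langle a_j\rangle\,\gamma_j^{\kappa/2}\int_{\Gamma_j}y^{\kappa/2}|\Theta_1'|\,|dz|.$$
By (3.2), $|\Theta_1'|$ changes by a bounded factor along horizontal segments of length $y$ at height $y$. The last integral is therefore at most
$$C\int_0^{y_*}y^{\kappa/2-1}\int_{G_j}|\Theta_1'(\lambda+iy)|\,d\lambda\,dy.$$
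Summing over $j$ and using (3.4) gives $\sum_j\langle a_j\rangle^{-3}\gamma_j^{-\kappa/2}B_j^2\le C$. Finally, $\langle a_j\rangle^3\gamma_j^{\kappa/4}\le C$ by (D). ∎

## 4. The Generalized Abel Map

Let $\mathsf E$ satisfy (U) and (D), and let $\mathsf E^m\in\mathcal K$. We write $\mathsf E^m\to\mathsf E$ if the gaps are labelled so that:

* for each $j\in J$, the endpoints of $G^m_j$ converge to those of $G_j$;
* for every $\delta>0$ there is a finite $J_0\subset J$ such that, for large $m$, all gaps of $\mathsf E^m$ with labels outside $J_0$ are shorter than $\delta$.

**Lemma 4.1.** *If $\mathsf E^m\to\mathsf E$, then $M_p^m\to M_p$ and $\omega_k^m\to\omega_k$ locally uniformly on $\mathbb C$. Moreover $\Theta_p^m\to\Theta_p$ locally uniformly on $\mathbb C_+$, and the frequencies with labels in $J$ converge.*

*Proof.* By Lemma 3.1 and iteration of (3.1), the functions $M_p^m$ and $\omega_k^m$ are locally bounded and equicontinuous. Every limit is harmonic off $\mathsf E$. It has the required values on $\mathsf E$, since each point of $\mathsf E$ is at distance $o(1)$ from $\mathsf E^m$. The maximum principle for bounded harmonic functions shows that the limit is unique. This also proves that $M_p$ exists.

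Formula (1.5) and Lemma 3.1 give the convergence of $\Theta_p^m$. The frequencies are recovered from $\Theta_p^m(i)$ by integrating the conjugate differential of $M_p^m$ into the gap. ∎

**Proposition 4.2.** *Let $\mathsf E^m\to\mathsf E$. Assume that either (i) $\mathsf E^m=\mathsf E_m$, or (ii) $\mathsf E$ has finitely many gaps. Then Theorem 1.1(a) holds with $\mathbb T^J$ in place of $\mathbb T^\infty$, and $\mathcal M^m$ converges in $L^2$ to a function $\mathcal M$ on $\mathbb T^J$. In case (ii), $\mathcal M$ is the finite-gap function of $\mathsf E$.*

*Proof.* Regard all functions as defined on one torus, with a coordinate for every label that occurs.

*Step 1: compactness.* By the Poincaré inequality on a product of circles, the squared $L^2$ distance from $\mathcal M^m$ to its average over the variables outside $J_0$ is at most $\sum_{j\notin J_0}(B_j^m)^2$. By Proposition 3.3, this is as small as we please for suitable $J_0$ and all large $m$.

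The averages are bounded in $H^1(\mathbb T^{J_0})$, since $\mathbb E\mathcal M^m=0$ by rotation invariance. Rellich's theorem shows that $(\mathcal M^m)$ is relatively compact in $L^2$. Every limit depends only on the coordinates in $J$.

Pass to a subsequence with $\mathcal M^m\to\mathcal M$. The frequencies converge and translations act continuously on $L^2$. Therefore the finite-gap solutions satisfy
$$u^m\to u:=\mathcal M(\alpha+x\eta^{(1)}+t\eta^{(p)})\quad\text{in }L^2_{\rm loc}(dx\,dt;L^2(d\alpha)).$$
By Lemma A.1 and interpolation, the convergence holds in probability in $C^\infty(\mathbb R^2)$. Along a further subsequence it holds almost surely.

Thus $u$ agrees almost everywhere with a smooth solution. Redefine $\mathcal M(\alpha)$ as the value of this solution at $(0,0)$. By Fubini's theorem, this changes $\mathcal M$ only on a null set.

*Step 2: convergence of divisors.* For almost every $\alpha$, the functions $r_\phi^m$ converge on $\mathbb C_+$ to the functions $r_\phi$ of $\varphi=u(\cdot,0)$. They have positive real part and are imaginary on the gaps. So they also converge locally uniformly across each $G_j$.

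It follows that $\sigma(\Lambda_\varphi)\subset\mathsf E$. Since $ir$ is strictly increasing on $G_j$, the pairs $(\mu_j^m,\epsilon_j^m)$, $j\in J$, converge to the divisor $D(\alpha)$ of $\varphi$.

*Step 3: the Abel series.* Consider first a set in $\mathcal K$. Comparison with the one-gap Martin function gives $M_1\ge\gamma_k/2$ on the vertical line through the midpoint of $G_k$. By the maximum principle, $\omega_k\le2M_1/\gamma_k$ to the left of that line, and $1-\omega_k\le2M_1/\gamma_k$ to its right. Consequently
$$|\omega_k^m(\mu_j)-\omega_k^m(a^m_j)|\le2B_j^m/\gamma_k^m\qquad(j\ne k).$$

The signs are independent. So for $k\in J_0$, the part of the series (1.3) for $\mathsf E^m$ outside $J_0$ has mean square at most $C_k\sum_{j\notin J_0}(B_j^m)^2$.

By Lemma 4.1, the marginals (1.4) for $\mathsf E^m$ converge to those for $\mathsf E$. Hence $\nu$ is a probability measure. By Fatou's lemma, the terms of (1.3) for $\mathsf E$ are square summable, uniformly in $D$. The series therefore converges $\nu$-almost surely, by the theorem of Rademacher.

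Truncating to $J_0$ now shows that the joint law of $(D^m(\alpha),\alpha)$, restricted to $J$, converges to the law of $(D,\mathcal A(D))$ with $D\sim\nu$. By Step 2, this limit is also the law of $(D(\alpha),\alpha)$. Hence
$$\mathcal A(D(\alpha))=\alpha\ \text{ for a.e. }\alpha,\qquad D(\mathcal A(D))=D\ \text{ for $\nu$-a.e. }D.$$
This proves Theorem 1.1(a), and shows that $D(\alpha)=\mathcal A^{-1}(\alpha)$.

*Step 4: identification of the limit.* On $G_j$, the boundary argument of $r$ equals $\pi/2$ to the left of $\mu_j$ and $-\pi/2$ to its right. We claim that it vanishes almost everywhere on $\mathsf E$.

In case (i), $\arg r^m$ vanishes on $\mathsf E$ for every $m$. The claim follows by dominated convergence in the Poisson integral.

In case (ii), let $r_{\mathsf E}$ be the finite-gap function (2.2) of $\mathsf E$. Formula (2.4) with $\zeta=z$ and $\zeta=\bar z$ expresses $\mathbb E(\operatorname{Im}r^m(z))^2$ through $\Theta_1^m$ and $\Theta_2^m$. Lemma 4.1 and Fatou's lemma give
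$$\mathbb E(\operatorname{Im}r(z))^2\le\mathbb E(\operatorname{Im}r_{\mathsf E}(z))^2.$$
The right side tends to zero as $z$ approaches an interior point of $\mathsf E$. Fatou's lemma now shows that, almost surely, $r$ is real almost everywhere on $\mathsf E$. Its boundary values are nonzero almost everywhere and have nonnegative real part, so the claim follows.

The boundary argument and the normalization $r(iy)\to1$ determine $r$. Thus $r$ is determined by $\mathcal A^{-1}(\alpha)$, and in case (ii) it equals $r_{\mathsf E}$. By (2.1) and the rotation rule, $\mathcal M$ is determined as well. It does not depend on the subsequence, so the whole sequence converges. ∎

## 5. Doubly Periodic Solutions

In this section the flow is NLS. Call a finite-gap set *rational* if all $\eta_j^{(1)}$ and $\eta_j^{(2)}$ are rational. Its reflectionless solutions are then periodic in both $x$ and $t$. Call it *nondegenerate* if the map $\mathcal F$ from the endpoints to $(\eta^{(1)},\eta^{(2)})$ has an invertible differential there.

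For the single gap $(b-A,b+A)$ we have $\mathcal F=(2b,\,4b^2+2A^2)$. So $\mathbb R\setminus(-1,1)$ is rational and nondegenerate.

**Proposition 5.1.** *Let $\mathsf E$ be rational and nondegenerate, and let $u$ be a reflectionless solution with spectrum $\mathsf E$. Let $I$ be a compact interval with $|\mathsf E\cap I|>0$, and let $\delta>0$ and $k\in\mathbb N$. There are a rational nondegenerate set $\tilde{\mathsf E}$ and a reflectionless solution $\tilde u$ with spectrum $\tilde{\mathsf E}$ such that*
$$|\tilde{\mathsf E}\cap I|\le\tfrac9{10}|\mathsf E\cap I|,\qquad\|\tilde u-u\|_{C^k(\mathbb R^2)}<\delta.$$

*Proof.* Constants may depend on $\mathsf E$ and $I$, but not on the large integer $N$.

Fix finitely many closed intervals in the interior of $\mathsf E\cap I$, of total length at least $\frac12|\mathsf E\cap I|$. Remove all intervals $(\frac lN,\frac lN+\frac1{4N})$, $l\in\mathbb Z$, contained in them. The number of these *new* gaps is comparable to $N$.

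Call a set *admissible* if it arises from this one by moving the new endpoints by at most $N^{-2}$ and the old endpoints by at most a small fixed amount. All admissible sets lie in one class $\mathcal K$.

*Step 1: pointwise bounds.* Surround each new gap by a concentric circle $C_j$ of radius $1/(2N)$. Surround each old gap by a contour $C_j$ at a fixed distance from all gaps. Every product $\tilde r$ as in (3.2) satisfies
$$|\log\tilde r(z)|\le\frac12\int_{\mathbb R\setminus\mathsf E'}\frac{d\lambda}{|\lambda-z|},$$
where $\mathsf E'$ is the admissible set. Hence $|\tilde r|^{\pm1}\le CN^{1/4}$ on the new contours and $|\tilde r|^{\pm1}\le C$ on the old ones. This applies to $\Theta_1'$ and to every $r_\phi$. The function $q$ changes sign across each gap, so Lemma 2.1 gives
$$|\partial_{\alpha_j}\mathcal M|\le CN^{-3/4}\ \ (j\text{ new}),\qquad|\partial_{\alpha_j}\mathcal M|\le C\ \ (j\text{ old}).\tag{5.1}$$

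Let $c_j\in G_j$ be the zeros of $P_1$. On $G_j$, the part of any product $\tilde r$ coming from the other gaps has modulus at most $CN^{1/4}$. Its logarithmic derivative there is $O(1/\gamma_j)$, so it varies by a bounded factor. The condition $\ell_j(P_1)=0$ therefore forces $\operatorname{dist}(c_j,\mathsf E')\ge c\gamma_j$. It follows that $|r(c_j)|\le CN^{1/4}$.

On a gap, $r$ and $f$ are imaginary and $|gh|=1+|f|^2$. So (2.3) gives $\mathbb E|r(c_j)|^2\ge\frac12$. Formula (2.4) at $z=\zeta=c_j$ now yields
$$\theta_j:=\frac{Y(c_j)}{P_1'(c_j)P_2(c_j)}=\frac1{4\,\mathbb E|r(c_j)|^2}\in\big[cN^{-1/2},\tfrac12\big].\tag{5.2}$$
In particular $4\sum_j\theta_j\ge2$ for large $N$.

*Step 2: the inverse of $d\mathcal F$.* Let $n$ be the total number of gaps. Denote by a dot the derivative along a variation of the endpoints $e$. Near $\overline{G_j}$ we have $\Theta_p=\eta_j^{(p)}/2+H\sqrt Y$ with $H$ holomorphic, and $P_p(e)=\frac12H(e)Y'(e)$ at the two endpoints.

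If $\deg Q<n$, then $\dot\Theta_pQ/\sqrt Y=O(z^{-2})$ at infinity. Its integrals over the $C_j$ therefore sum to zero. Computing the residues at the endpoints gives the Rauch-type formula
$$\sum_e\dot e\,\frac{P_p(e)Q(e)}{Y'(e)}=\frac1{4\pi i}\sum_j\dot\eta_j^{(p)}\oint_{C_j}\frac Q{\sqrt Y}\,dz.\tag{5.3}$$

Fix an endpoint $e_0$, and put
$$\beta=\frac{4\sum_j\theta_j/(c_j-e_0)}{1-4\sum_j\theta_j},\qquad w(z)=\frac1{z-e_0}+\beta,$$
$$Q_2=P_1\sum_j\frac{\theta_jw(c_j)}{z-c_j},\qquad Q_1=\frac{wY-P_2Q_2}{P_1}.$$
By (5.2), the polynomial $wY-P_2Q_2$ vanishes at every $c_j$. By the choice of $\beta$, its coefficient of $z^{2n}$ vanishes. So $Q_1$ and $Q_2$ are polynomials of degree less than $n$, and $P_1Q_1+P_2Q_2=wY$.

Add (5.3) for $(p,Q)=(1,Q_1)$ and $(2,Q_2)$. The left sides sum to $\dot e_0$. By Step 1 and (1.5), both $Q_1/\sqrt Y$ and $Q_2/\sqrt Y$ are bounded on the contours by a fixed power of $N$. Thus, on all admissible sets,
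$$\|(d\mathcal F)^{-1}\|_{\ell^\infty\to\ell^\infty}\le N^{C_0}.\tag{5.4}$$

*Step 3: rational frequencies.* Keep the new gaps in their initial positions, and regard the old frequencies as functions of the old endpoints. By Lemma 4.1, these functions converge uniformly, as $N\to\infty$, to the map $\mathcal F$ of $\mathsf E$. That map is a local diffeomorphism. By Brouwer's theorem, we can move the old endpoints by $o(1)$ so that the old frequencies are exactly those of $\mathsf E$.

Choose an integer $T\in[N^{C_0+3},2N^{C_0+3}]$ divisible by the denominators of the old frequencies. Round the new frequencies to $T^{-1}\mathbb Z$, keeping the old ones fixed. By (5.4), the corresponding segment in frequency space lifts to a path of admissible sets, along which each endpoint moves by at most $N^{-3}$.

We obtain rational nondegenerate sets $\mathsf E^N\to\mathsf E$ with the same old frequencies as $\mathsf E$, and
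$$|\mathsf E^N\cap I|\le\big(\tfrac78+o(1)\big)|\mathsf E\cap I|.$$

*Step 4: random phases.* Let $\bar{\mathcal M}^N$ be the average of $\mathcal M^N$ over the new angles. By Proposition 4.2(ii), $\bar{\mathcal M}^N\to\mathcal M$ in $L^2$. By (5.1) these functions are uniformly Lipschitz, so the convergence is uniform.

Let $u^N$ have the same old angles as $u$, and independent uniformly distributed new angles. We use McDiarmid's inequality [McD]. If changing the $j$-th of several independent variables changes a real function $X$ by at most $d_j$, then
$$\mathbb P(|X-\mathbb EX|>s)\le2\exp\Big(-2s^2\Big/\sum_jd_j^2\Big).$$
By (5.1), here $\sum_jd_j^2\le CN^{-1/2}$. Thus for fixed $s>0$, all large $N$, and every $(x,t)$,
$$\mathbb P\big(|u^N(x,t)-u(x,t)|>s\big)\le4e^{-cs^2\sqrt N}.$$

Both solutions have period $2\pi T$ in each variable. Their derivatives of each order are bounded independently of $N$ and of the angles. Indeed, $f,g,h$ are uniformly bounded on a large fixed circle, so their Laurent coefficients are bounded and (A.1) applies.

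A union bound over an $s$-net of $O(T^2/s^2)$ points now gives angles for which $\sup_{\mathbb R^2}|u^N-u|\le Cs$. Take $s$ small and interpolate to obtain the $C^k$ estimate. ∎

## 6. Proof of Main Theorems

*Proof of Theorem 1.1.* Proposition 4.2(i) and its proof give part (a), the convergence of $\mathcal M_n$, the smooth solution, and the identification of its divisor.

*Almost periodicity.* By Lemma A.1, the derivatives of $\mathcal M_n$ along the two flows are bounded in $L^2$. The same is then true of $\mathcal M$, by Fatou's lemma for its Fourier coefficients. Choose Fourier partial sums $\mathcal P_l$ such that $\mathcal M-\mathcal P_l$ and its two flow derivatives have $L^2$ norms at most $2^{-l}$.

Put $v_l=(\mathcal M-\mathcal P_l)(\alpha+x\eta^{(1)}+t\eta^{(p)})$. By the pointwise ergodic theorem, the mean of $|v_l|^2$ over $\mathbb R^2$ exists almost surely and has expectation at most $4^{-l}$. Hence these means tend to zero almost surely. This is Besicovitch almost periodicity in $(x,t)$.

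By the one-dimensional Sobolev inequality, the same argument applies to the time mean of $\sup_{|x|\le L}|v_l|^2$ and to the space mean of $\sup_{|t|\le L}|v_l|^2$, for each integer $L$. This proves (b).

*The spectrum.* We know that $\sigma(\Lambda_{u(\cdot,0)})\subset\mathsf E$. Suppose that an open interval $I$ meets $\mathsf E$ but not the spectrum. Then $ir$ is real and strictly increasing on $I$.

Since $\arg r=0$ almost everywhere on $\mathsf E$, we get $|\mathsf E\cap I|=0$. As $\mathsf E$ has no isolated points, $I$ contains infinitely many gaps. By (1.4), almost surely every gap contains a zero of $r$. This contradicts monotonicity, so the spectrum is $\mathsf E$.

*Eigenvalues.* Let $I$ be a compact interval, and put $I_y=\{\lambda\in I:\operatorname{dist}(\lambda,\mathsf E)\le y\}$. By (2.3), Lemma 3.2, (3.4) and Fatou's lemma,
$$\mathbb E\int_{I_y}y\,|f(\lambda+iy)|^2\,d\lambda\le C_I\,y^\kappa\log\frac{2y_*}y\longrightarrow0\qquad(y\to0).$$
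An atom of mass $m>0$ of the Herglotz measure of $if$, in the interior of $I$, would make the integral at least $m^2/2$ for all small $y$. By Fatou's lemma there is almost surely no such atom. This proves (c). ∎

*Proof of Corollary 1.2.* A set of measure zero supports no absolutely continuous spectrum, so the first claim follows from Theorem 1.1(c). For the second, (2.2) and the rotation rule give $|\mathcal M_n|\le\frac12\sum_j\gamma_j$. ∎

*Proof of Theorem 1.3.* Start with the plane wave $u_0=e^{-2it}$, whose spectrum is $\mathbb R\setminus(-1,1)$. Applying Proposition 5.1 finitely many times at each stage, we construct doubly periodic solutions $u_m$ whose spectra satisfy
$$|\mathsf E^m\cap[-m-1,m+1]|\le2^{-m}.$$

Let $L_m\ge m$ be a spatial period of $u_m$. The set $\mathsf E^m$ has finitely many gaps. So there is $\delta_m\le e^{-L_m^2}$ such that the closed $\delta_m$-neighborhood of $\mathsf E^m$ meets $[-m,m]$ in measure at most $2^{1-m}$. Make all later perturbations so small that their $C^m(\mathbb R^2)$ norms sum to at most $\delta_m$.

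The $u_m$ then converge, uniformly with all derivatives, to a solution $u$. Since $\|\Lambda_{u(\cdot,t)}-\Lambda_{u_m(\cdot,t)}\|\le\delta_m$, the spectrum of $\Lambda_{u(\cdot,t)}$ has measure zero.

Eigenvalues are excluded by Gordon's argument [G]. By the Cayley–Hamilton theorem, a solution of the eigenvalue equation for $u_m(\cdot,t)$ with norm $1$ at the origin has norm at least $\frac12$ at one of the points $-L_m,L_m,2L_m$. At these points, the solution for $u(\cdot,t)$ with the same initial value differs from it by at most $e^{CL_m}\delta_m\to0$. So no nontrivial solution tends to zero at both $\pm\infty$, as an eigenfunction must. ∎

## Appendix A. Local Bounds from the AKNS Recursion

For a finite-gap solution, evaluate $f,g,h$ at the point $(x,t)$ and expand at infinity:
$$\Phi=\begin{bmatrix}f&-g\\h&-f\end{bmatrix}=\sum_{k\ge0}\Phi_kz^{-k},\qquad f=\sum_k f_kz^{-k},\quad g=\sum_k g_kz^{-k}.$$
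Here $\Phi_0=\operatorname{diag}(1,-1)$, $f_1=0$, $g_1=u$ and $f_2=|u|^2/2$. Let $t_p$ be the time of the $p$-th flow, so that $t_1=x$. The Lax equations [GH] read
$$\partial_{t_p}\Phi_k=-i2^{p-1}\sum_{l=0}^p[\Phi_l,\Phi_{k+p-l}].\tag{A.1}$$
In particular $\partial_{t_p}u=-2^pi\,g_{p+1}$.

**Lemma A.1.** *Uniformly over $\mathcal K$, we have $\mathbb E\|\Phi_k\|^2\le C_k$. For every square $Q\subset\mathbb R^2$ and every $k$, the norm $\|u\|_{C^k(Q)}$ is bounded in probability, uniformly over $\mathcal K$.*

*Proof.* The Laurent coefficients of $r$ are $f_k-\operatorname{Re}g_k$. By rotation invariance, the coefficient of $z^{-k}\zeta^{-k}$ on the left of (2.4) is $4\,\mathbb E(f_k^2+\frac12|g_k|^2)$. On the right, it is a fixed polynomial in finitely many moments of $M_1$ and $M_2$. These are bounded by Lemma 3.1, which proves the first claim.

By invariance of Haar measure, each $\|\Phi_k\|_{L^2(Q)}$ is then bounded in probability. We improve this with (A.1). Each bound below depends on only finitely many of these norms.

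1. Both $\Phi_2$ and $\partial_t\Phi_2$ lie in $L^1(Q)$. Since $f_2=|u|^2/2$, we get $\Phi_1\in L^\infty_tL^2_x$.
2. Hence $\partial_x\Phi_k\in L^2_tL^1_x$, and so $\Phi_k\in L^2_tL^\infty_x$, for every $k$.
3. Hence $\partial_t\Phi_k\in L^1_tL^\infty_x$, and so $\Phi_k\in L^\infty(Q)$, for every $k$.

Finally, (A.1) expresses every derivative of $u$ as a polynomial in the entries of the $\Phi_k$. ∎
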